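\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Leb}{{\mathrm{Leb}}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cS}{{\mathcal S}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Rigidity and Flexibility of Zero-Measure Spectrum]{Rigidity and Flexibility of Zero-Measure Spectrum for One-Frequency Schr\"odinger Operators}
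\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quasi-periodic Schr\"odinger operators with an arbitrary irrational frequency. Among all trigonometric polynomial sampling functions, only the critical almost Mathieu potential gives a spectrum of zero Lebesgue measure. Moreover, a trigonometric polynomial whose leading coefficient does not have modulus one admits at most countably many critical energies, and so it produces no singular continuous spectrum for almost every frequency and phase. The main tool is a unique continuation principle for the complexified Lyapunov exponent. We also show that rigidity fails in the analytic category: for each Diophantine frequency, the critical almost Mathieu potential lies in an infinite-dimensional family of real-analytic sampling functions for which every energy in the spectrum is critical and the spectrum is a Cantor set of measure zero.
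\end{abstract}

\maketitle

\section{Introduction}

Fix an irrational number $\alpha$ and a real-analytic \emph{sampling function} $f : \T \to \R$, where $\T = \R/\Z$. The operators
$$
[H_x \psi](n) = \psi(n+1) + \psi(n-1) + f(x + n\alpha) \psi(n), \quad x \in \T,
$$
act in $\ell^2(\Z)$ and have a common spectrum $\Sigma$, which is compact and has no isolated points. We write $\omega = e^{2\pi i \alpha}$ and $f(x) = V(e^{2\pi i x})$, where $V(z) = \sum_k V_k z^k$ and $V_{-k} = \overline{V_k}$. We call $f$ a \emph{trigonometric polynomial of degree} $d$ if $V_d \neq 0$ and $V_k = 0$ for $k > d$.

For $E \in \C$, the \emph{Schr\"odinger cocycle} and its iterates are
$$
A^E(z) = \begin{pmatrix} E - V(z) & -1 \\ 1 & 0 \end{pmatrix}, \qquad A^E_N(z) = A^E(\omega^{N-1} z) \cdots A^E(z).
$$
Every circle $|z| = e^s$ in the domain of $V$ carries a \emph{Lyapunov exponent}
$$
L(E,s) = \lim_{N \to \infty} \frac1N \Av_{|z| = e^s} \log \|A^E_N(z)\|,
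$$
where $\Av$ denotes the mean with respect to arc length. We set $L(E) = L(E,0)$. For real $E$, the right derivative $\kappa(E)$ of $L(E,\cdot)$ at $0$ is a non-negative integer, called the \emph{acceleration}. Following Avila \cite{A15}, an energy $E \in \Sigma$ is \emph{supercritical} if $L(E) > 0$, \emph{subcritical} if $L(E) = \kappa(E) = 0$, and \emph{critical} if $L(E) = 0 < \kappa(E)$.

We are interested in when $\Leb(\Sigma) = 0$. Damanik and Lenz \cite{DL22} showed that this happens for a generic continuous sampling function over an aperiodic subshift satisfying the Boshernitzan condition, and they asked how common it is over a circle rotation. In the analytic category, the classical example is the critical almost Mathieu operator, $f(x) = 2\cos 2\pi x$, by work of Last \cite{L94} and Avila and Krikorian \cite{AK06}. To our knowledge, no other analytic example was known, apart from its trivial modifications. Our first result shows that there is no other example among trigonometric polynomials.

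\begin{theorem}\label{t.rigid}
Let $\alpha$ be irrational and let $f$ be a trigonometric polynomial of degree $d \geq 1$. The following are equivalent:
\begin{itemize}
\item[(i)] $\Leb(\Sigma) = 0$.
\item[(ii)] Every $E \in \Sigma$ is critical.
\item[(iii)] $f(x) = c + 2\cos 2\pi(dx + \theta)$ for some $c, \theta \in \R$.
\end{itemize}
\end{theorem}

This comes from a description of the level sets of the Lyapunov exponent. Put $\Sigma_j = \{ E \in \Sigma : \kappa(E) = j \}$. If $f$ has degree $d$, then $\Sigma = \Sigma_0 \cup \dots \cup \Sigma_d$.

\begin{theorem}\label{t.level}
Let $\alpha$ be irrational and let $f$ be a trigonometric polynomial of degree $d \geq 1$.

{\rm (a)} If $0 < j < d$, every level set of $L|_{\Sigma_j}$ consists of isolated points.

{\rm (b)} On $\Sigma_d$ we have $L = \log |V_d|$. Consequently, if $|V_d| \neq 1$, there are at most countably many critical energies.

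{\rm (c)} If $L$ is constant on $\Sigma$ and no energy is subcritical, then $f(x) = c + 2\lambda \cos 2\pi(dx + \theta)$ for some $c, \theta \in \R$ and $\lambda \geq 1$, and the constant is $\log \lambda$.
\end{theorem}

\begin{coro}\label{c.nosc}
Let $f$ be a trigonometric polynomial of degree $d \geq 1$ with $|V_d| \neq 1$. Then, for almost every $(\alpha,x)$, the operator $H_x$ has no singular continuous spectrum.
\end{coro}

\begin{remark}
(a) Avila \cite{A15} proved that $L$ is real-analytic on each $\Sigma_j$ and that a \emph{typical} analytic $f$ has no critical energies. His argument perturbs $f$. For a given $f$, it leaves open the possibility that the analytic function describing $L$ on $\Sigma_j$ vanishes identically. Theorem~\ref{t.level}(a) excludes this. Thus, the spectral dichotomy of \cite{A15, A23} holds along every family $\lambda f$ of trigonometric polynomials, at all couplings except possibly $\lambda = \pm 1/|V_d|$. The almost Mathieu family shows that this exception is needed.
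\\[1mm]
(b) Theorem~\ref{t.level}(c) is a converse to the Aubry-Andr\'e formula $L|_\Sigma = \max\{0, \log \lambda\}$, proved in \cite{BJ02}.
\\[1mm]
(c) If $|V_d| = 1$ and $f$ is not a cosine, then $\Leb(\Sigma) > 0$ by Theorem~\ref{t.rigid}. We do not know whether the set of critical energies can be uncountable in this case.
\\[1mm]
(d) The implication (i) $\Rightarrow$ (ii) and Corollary~\ref{c.nosc} use Avila's solution of the almost reducibility conjecture \cite{A10, A23}, as stated in Section~\ref{s.rigid}. The other results do not depend on it.
\end{remark}

One might expect Theorem~\ref{t.rigid} to extend to all analytic sampling functions. It does not. Recall that $\alpha$ is \emph{Diophantine} if $|\omega^k - 1| \geq c|k|^{-p}$ for some $c,p > 0$ and all $k \neq 0$.

\begin{theorem}\label{t.flex}
Let $\alpha$ be Diophantine. There are $R > 5$ and $\delta > 0$ with the following property. To each holomorphic function $h$ on $\{|E| < R\}$ with $\|h\|_\infty < \delta$ one can assign a real-analytic $f_h : \T \to [-3,3]$, injectively and continuously in the uniform norms, so that $f_0(x) = 2\cos 2\pi x$ and the operators with sampling function $f_h$ satisfy:

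{\rm (a)} $L(E) = \max\{0, \Re h(E)\}$ for $E \in \Sigma$. Such an energy is subcritical, critical, or supercritical according to whether $\Re h(E)$ is negative, zero, or positive.

{\rm (b)} If $h$ is purely imaginary on the real axis, then every $E \in \Sigma$ is critical and $\Sigma$ is a Cantor set of zero Lebesgue measure. If in addition $h$ is not constant, then $f_h$ is not a trigonometric polynomial.
\end{theorem}

Let us describe the method and its sources. For a trigonometric polynomial, the piecewise affine function $L(E,\cdot)$ has $2d$ turning points. Ge, Jitomirskaya, You, and Zhou \cite{GJYZ} identified them with the Lyapunov exponents of the dual operator. Han and Schlag \cite{HS} related the acceleration to the zeros of Dirichlet determinants, whose study goes back to Goldstein and Schlag \cite{GS08}. If Theorem~\ref{t.level}(a) failed, the turning points would obey a linear relation on an open set of complex energies, and this relation is false for large $|E|$. The difficulty is to continue the relation across the set where turning points collide, about which we know nothing. We do this in Theorem~\ref{t.uc}, by approximating the turning points exponentially well by algebraic functions of controlled degree. The principle that fast rational approximation forces quasi-analytic behavior is due to Beurling and Gonchar; see \cite{G72}. The approximation starts from an observation of Jitomirskaya \cite{J99}: a generalized eigenfunction makes the determinants small along a long piece of an orbit. Theorem~\ref{t.flex} combines the diagonalization scheme of Craig \cite{C83} and P\"oschel \cite{P83} with an argument of conformal welding type.

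Sections~\ref{s.turn} and~\ref{s.zeros} introduce the turning points and approximate them. Unique continuation is the subject of Section~\ref{s.uc}. Theorems~\ref{t.rigid} and~\ref{t.level} and Corollary~\ref{c.nosc} are derived in Section~\ref{s.rigid}, and Theorem~\ref{t.flex} in Section~\ref{s.flex}. Two appendices supply auxiliary statements, one on the measure of the supercritical spectrum and one on diagonalization.

\section{Turning Points of the Complexified Lyapunov Exponent}\label{s.turn}

In this section we collect the facts about cocycles that we need and define the turning points. The following results are known.

\begin{itemize}
\item[(F1)] The Lyapunov exponent of an analytic $\SL(2,\C)$ cocycle is jointly continuous in the frequency and the cocycle at every irrational frequency. The approximating frequencies may be rational \cite{AJS14, BJ02}.

\item[(F2)] The function $L(E,\cdot)$ is convex and piecewise affine with integer slopes. If $L(E,s) > 0$, then $A^E$ is uniformly hyperbolic on $|z| = e^s$ if and only if $L(E,\cdot)$ is affine near $s$. Uniform hyperbolicity is an open condition. Where it holds, $L(\cdot,s)$ is harmonic, and the stable and unstable directions are holomorphic in $z$ \cite{A15}.

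\item[(F3)] Given $s$, $\varepsilon > 0$, and a compact set of energies, there is $C$ such that $\|A^E_N(z)\| \leq C e^{(L(E,s) + \varepsilon)N}$ for these energies, all $N \geq 0$, all $z$ near the circle $|z| = e^s$, and all frequencies near $\alpha$. This follows from Furman's uniform upper bound \cite{F97} at a single scale, submultiplicativity, and (F1).

\item[(F4)] If $A^E$ is not uniformly hyperbolic on $|z| = e^s$, then there are a point $z_*$ on this circle and vectors with $v_{n+1} = A^E(\omega^n z_*) v_n$ and $\|v_n\| \leq \|v_0\| = 1$ for all $n \in \Z$. On the unit circle, $A^E$ is uniformly hyperbolic if and only if $E \notin \Sigma$ \cite{DFLY16, J86}.
\end{itemize}

\begin{lemma}\label{l.bounded}
In the situation of {\rm (F3)} and {\rm (F4)}, we have
$$
\|v_n\| \, \|A^E_{k+l}(\omega^{n-k} z_*)\| \leq 2C e^{(L(E,s) + \varepsilon) \max\{k,l\}} \quad \text{for } n \in \Z, \; k,l \geq 0.
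$$
\end{lemma}

\begin{proof}
Let $B_1, B_2 \in \SL(2,\C)$ and let $v,w$ be orthonormal. For every vector $y$, we have $|w^* B_1 y| = |\det(v, B_1 y)| = |\det(B_1^{-1} v, y)|$, so $\|w^* B_1\| = \|B_1^{-1} v\|$. Inserting $vv^* + ww^*$ between the two matrices gives
$$
\|B_2 B_1\| \leq \|B_2 v\| \|B_1\| + \|B_2\| \|B_1^{-1} v\|.
$$
Take $v = v_n/\|v_n\|$, $B_1 = A^E_k(\omega^{n-k} z_*)$, and $B_2 = A^E_l(\omega^n z_*)$.
\end{proof}

From here through Section~\ref{s.rigid}, $f$ is a trigonometric polynomial of degree $d \geq 1$.

\begin{lemma}\label{l.large}
Suppose that $|E - V(z)| \geq t > 3$ for $|z| = e^s$. Then the slope of $L(E,\cdot)$ at $s$ is the winding number of $E - V$ on this circle, and $L(E,s)$ differs from $\Av_{|z| = e^s} \log|E - V(z)|$ by at most $1/t$.
\end{lemma}

\begin{proof}
By the contraction principle, $m(\omega z) = (E - V(z) - m(z))^{-1}$ has a holomorphic solution with $|m| \leq 1/2$ on an annulus around the circle. The vector $(1,m(z))$ spans the unstable direction, so $L(E,\cdot)$ is the circular mean of $\log|E - V - m|$. The assertions follow from Jensen's formula and Rouch\'e's theorem.
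\end{proof}

In particular, $L(E,s) = \log|V_d| + d|s|$ for large $|s|$. By (F2) there are unique numbers $s_1(E) \leq \dots \leq s_{2d}(E)$, the \emph{turning points}, such that
\begin{equation}\label{e.turn}
L(E,s) = \log|V_d| + \frac12 \sum_{i=1}^{2d} |s - s_i(E)|.
\end{equation}
They are continuous in $E \in \C$ by (F1). Since $f$ is real, we have
\begin{equation}\label{e.sym}
L(\overline{E}, -s) = L(E,s).
\end{equation}
Applying Lemma~\ref{l.large} on the four circles with $|s| = \frac1d \log|E/V_d| \pm \varepsilon$, we find that
\begin{equation}\label{e.infty}
|s_i(E)| = \tfrac1d \log|E/V_d| + o(1) \quad \text{as } |E| \to \infty, \text{ for every } i.
\end{equation}
For $E \notin \Sigma$, the function $L(E,\cdot)$ is affine near $0$. Its slope there is an integer that depends continuously on $E$ in the connected set $\C \setminus \Sigma$ and vanishes for large $|E|$. By convexity,
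\begin{equation}\label{e.pos}
L(E,s) \geq L(E) > 0 \quad \text{for } E \in \C \setminus \Sigma, \; s \in \R.
\end{equation}

Finally, let $p_n/q_n$ be the continued fraction convergents of $\alpha$. Recall that $|q_n \alpha - p_n| < 1/q_{n+1}$, and that any $q_n$ consecutive points of an orbit of $x \mapsto x + \alpha$ are more than $1/(2q_n)$ apart.

\section{Zeros of Dirichlet Determinants}\label{s.zeros}

In this section we show that the turning points are exponentially close to the logarithms of the moduli of many zeros of a polynomial. No arithmetic condition on $\alpha$ is needed.

Let $D_N(z,E)$ be the upper left entry of $A^E_N(z)$. It is the characteristic polynomial of the tridiagonal matrix with diagonal entries $V(z), \ldots, V(\omega^{N-1}z)$ and off-diagonal entries $1$. The polynomial $P_N(z,E) = z^{dN} D_N(z,E)$ has degree $2dN$ in $z$ and total degree at most $3dN$. Its leading and constant coefficients in $z$ are non-zero and independent of $E$. We list its zeros, with multiplicity, as $z_a(E)$, $1 \leq a \leq 2dN$.

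\begin{prop}\label{p.zeros}
Let $E \in \C \setminus \Sigma$.

{\rm (a)} The measures $\frac1N \sum_a \delta_{\log|z_a(E)|}$ converge weakly to $\sum_i \delta_{s_i(E)}$ as $N \to \infty$.

{\rm (b)} If $N = 3q_n$ and $n$ is large enough, then for each $i$ at least $N/6$ indices $a$ satisfy
$$
\big| \log|z_a(E)| - s_i(E) \big| \leq \exp\Big( -\frac{L(E)}{120 d} N \Big).
$$
\end{prop}

\begin{proof}
(a) Put $J_N(s) = \frac1N \Av_{|z| = e^s} \log|D_N(z,E)|$. By \eqref{e.pos} and (F2), the cocycle is uniformly hyperbolic on each open annulus complementary to the circles $|z| = e^{s_i}$. Neither coordinate axis is invariant under $A^E$. Hence the points where the stable direction is $\C e_1$, or the unstable direction is $\C e_2$, form a discrete subset of each such annulus. On a circle avoiding these points, $|D_N|$ is uniformly comparable to $\|A^E_N\|$ for large $N$. Thus $J_N(s) \to L(E,s)$ for a dense set of $s$, and then for all $s$ by convexity. By Jensen's formula and \eqref{e.turn}, the measures in the statement are the second derivatives of $J_N$ and $L(E,\cdot)$. They all have mass $2d$, so (a) follows.

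\smallskip

(b) Write $q = q_n$, $s = s_i(E)$, $u = L(E,s) \geq L(E)$, and $\varepsilon = u/100$. By (F2), the cocycle is not uniformly hyperbolic on $|z| = e^s$. Take $z_*$ from (F4) and set $w_k = \omega^{-k} z_*$ for $q \leq k < 2q$. Lemma~\ref{l.bounded}, applied to $v_0$ with $l = 3q - k$, gives for large $n$
\begin{equation}\label{e.small}
|D_N(w_k,E)| \leq e^{3uN/4}.
\end{equation}
The $q$ discs $\Delta_k = \{ |z - w_k| < e^s/q \}$ are disjoint, and $|D_N| \leq e^{(u + \varepsilon)N}$ on each of them by (F3).

On the circle $|z| = e^s$, the function $\frac1N \log|D_N|$ is at most $u + o(1)$, and its mean tends to $u$. So it is smaller than $u - \varepsilon$ only on a set of measure $o(1)$. Hence, for all but $o(q)$ values of $k$, there is a point $w_k'$ with
$$
|w_k' - w_k| \leq e^s/(2q) \quad \text{and} \quad |D_N(w_k',E)| \geq e^{(u - \varepsilon)N}.
$$
As there are $6dq$ zeros, at most $q/4$ discs contain more than $24d$ of them. Therefore at least $q/2 = N/6$ discs contain both a point $w_k'$ and at most $24d$ zeros.

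In such a disc write $e^{-(u + \varepsilon)N} D_N = BG$, where $B$ is the Blaschke product of the zeros in the disc and $0 < |G| \leq 1$. Harnack's inequality yields
$$
-\log|G(w_k)| \leq -3\log|G(w_k')| \leq 6\varepsilon N.
$$
Together with \eqref{e.small}, this gives
$$
\prod_{z_a \in \Delta_k} q \, |z_a/w_k - 1| = |B(w_k)| \leq e^{-uN/5}.
$$
So some $z_a \in \Delta_k$ obeys $|z_a/w_k - 1| \leq q^{-1} e^{-uN/(120d)}$, which proves (b).
\end{proof}

\section{Unique Continuation for Turning Points}\label{s.uc}

In this section we prove the principle behind our rigidity results.

\begin{theorem}\label{t.uc}
Let $r \geq 1$, $\sigma_1, \ldots, \sigma_r \in \{\pm 1\}$, and $c \in \R$. The set
$$
Z = \Big\{ E \in \C \setminus \Sigma : \sum_{l=1}^r \sigma_l s_{i_l}(E) = c \text{ for some } i_1, \ldots, i_r \in \{1, \ldots, 2d\} \Big\}
$$
either has zero area or is all of $\C \setminus \Sigma$. If $c \neq 0$, it has zero area.
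\end{theorem}

\begin{proof}
Let $\Delta$ be a disc whose closure lies in $\C \setminus \Sigma$. We will show that the indicator function $1_Z$ belongs to the Sobolev space $H^1(\Delta)$. An indicator function in $H^1(\Delta)$ is almost everywhere constant. Since $\C \setminus \Sigma$ is connected and $Z$ is relatively closed, the first assertion will follow. The second then follows from \eqref{e.infty}: as $|E| \to \infty$, each of the sums in question is an integer multiple of $\frac1d \log|E/V_d|$ up to $o(1)$, so it cannot equal $c \neq 0$.

\smallskip

\textit{Step 1: Two degree bounds.} Let $\widetilde P_N$ be the product of the distinct irreducible factors of $P_N$. Away from the finitely many zeros of its discriminant with respect to $z$, the $z_a(E)$ can be labeled so that they are locally holomorphic. We discard these finitely many energies. For each of the $M = (2dN)^r$ tuples $\ba = (a_1, \ldots, a_r)$, put
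$$
R_\ba = e^{-c} \prod_{l=1}^r z_{a_l}^{\sigma_l}, \qquad X_\ba = \log|R_\ba|, \qquad Y_\ba = R_\ba'/R_\ba,
$$
where the prime denotes $d/dE$. Note that $|\nabla X_\ba| = |Y_\ba|$. Sums and products over all $\ba$ do not depend on the labeling.

By Gershgorin's theorem, $|V(\omega^k z_a) - E| \leq 2$ for some $k$. Hence $|z_a|^{\pm 1} \leq C(1 + |E|)$. For $y \in \C$, the function $\prod_\ba (y - R_\ba(E))$ is thus single-valued, bounded near the discarded energies, and $O(|E|^{rM})$ at infinity. So it is a polynomial in $E$ of degree at most $rM$. It vanishes identically for only finitely many $y$. For all other $y$, there are at most $rM$ pairs $(E,\ba)$ with $R_\ba(E) = y$. The area formula, applied with the density $|y|^{-2}$, gives for each $\delta > 0$
\begin{equation}\label{e.area1}
\int_\C \sum_\ba 1_{\{|X_\ba| \leq \delta\}} |Y_\ba|^2 \leq rM \int_{|\log|y|| \leq \delta} |y|^{-2} = 4\pi r M \delta.
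\end{equation}
All integrals in this proof are with respect to area.

Next, $K_a = z_a \partial_z \widetilde P_N(z_a,E)$ is non-zero, and $K_a z_a'/z_a = -\partial_E \widetilde P_N(z_a,E)$. Both expressions are $O((1 + |E|)^{3dN})$. By the same reasoning as before,
$$
\prod_\ba \big[ (y - Y_\ba) K_{a_1} \cdots K_{a_r} \big]
$$
is a polynomial in $E$ of degree at most $3drNM$. For all but finitely many $y$, this number bounds the number of pairs $(E,\ba)$ with $Y_\ba(E) = y$. Consequently,
\begin{equation}\label{e.area2}
\int_\C \sum_\ba 1_{\{e^{-N} \leq |Y_\ba| \leq 1\}} \Big| \frac{Y_\ba'}{Y_\ba} \Big|^2 \leq 3drNM \int_{e^{-N} \leq |y| \leq 1} |y|^{-2} = 6\pi d r N^2 M.
\end{equation}

\smallskip

\textit{Step 2: A bounded sequence in $H^1(\Delta)$.} Let $\chi_N(t) = \min\{1, \frac1N \log^+ \frac1t\}$, with $\chi_N(0) = 1$, and define
$$
\varphi_N = \frac1M \sum_\ba \chi_N \big( \max\{ |X_\ba|, |Y_\ba| \} \big).
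$$
This function takes values in $[0,1]$ and is locally Lipschitz off a finite set. Consider the gradient of one summand. Where $|X_\ba| > |Y_\ba|$, its length is at most $|Y_\ba|/(N|X_\ba|) \leq 1/N$. Almost everywhere else, its length is at most $\frac1N |Y_\ba'/Y_\ba| \, 1_{\{e^{-N} \leq |Y_\ba| \leq 1\}}$. The Cauchy-Schwarz inequality and \eqref{e.area2} give
$$
\int_\Delta |\nabla \varphi_N|^2 \leq N^{-2} \operatorname{area}(\Delta) + 6\pi d r.
$$
Finite sets are removable for $H^1$, so $(\varphi_N)$ is bounded in $H^1(\Delta)$.

\smallskip

\textit{Step 3: The limit.} We let $N \to \infty$ along the sequence $3q_n$. If $E \in \Delta \setminus Z$, Proposition~\ref{p.zeros}(a) provides $\delta > 0$ such that $|X_\ba(E)| \geq \delta$ for all but $o(M)$ tuples. Hence $\varphi_N \to 0$ almost everywhere on $\Delta \setminus Z$.

Let $\gamma = \min\{1, \inf_\Delta L/(120d)\} > 0$. If $E \in \Delta \cap Z$ and $N$ is large, Proposition~\ref{p.zeros}(b) provides at least $(N/6)^r = (12d)^{-r} M$ tuples with $|X_\ba(E)| \leq r e^{-\gamma N}$. By \eqref{e.area1}, the set of energies for which some tuple obeys both
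$$
|X_\ba| \leq r e^{-\gamma N} \quad \text{and} \quad |Y_\ba| > e^{-\gamma N/3}
$$
has area at most $4\pi r^2 M e^{-\gamma N/3}$. These areas are summable. By the Borel-Cantelli lemma,
$$
\liminf \varphi_N \geq b := (12d)^{-r} \gamma/3 \quad \text{almost everywhere on } \Delta \cap Z.
$$
Thus $\min\{\varphi_N, b\}$ is bounded in $H^1(\Delta)$ and converges to $b 1_Z$ almost everywhere. It follows that $1_Z \in H^1(\Delta)$.
\end{proof}

\section{Rigidity for Trigonometric Polynomials}\label{s.rigid}

In this section we deduce Theorem~\ref{t.level} from Theorem~\ref{t.uc} and then draw the spectral conclusions.

\begin{proof}[Proof of Theorem~\ref{t.level}]
(a) Let $E_0 \in \Sigma_j$ with $0 < j < d$. By \eqref{e.sym}, the turning points at a real energy are symmetric about $0$. On $\Sigma_j$, exactly the middle $2j$ of them vanish. Set
$$
w(E) = \sum_{i > d+j} s_i(E) - \sum_{i \leq d-j} s_i(E).
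$$
Then $w(E_0) > 0$, and $L = \log|V_d| + w/2$ on $\Sigma_j$. Fix $0 < s < s_{d+j+1}(E_0)$. For complex $E$ near $E_0$, formula \eqref{e.turn} gives
$$
L(E,s) + L(E,-s) = 2\log|V_d| + \sum_i \max\{s, |s_i(E)|\} = 2\log|V_d| + 2js + w(E).
$$
Since $L(E_0, \pm s) \geq js > 0$, (F2) shows that $w$ is harmonic on a disc centered at $E_0$. Moreover, $w(\overline E) = w(E)$ by \eqref{e.sym}.

Suppose $E_0$ is not isolated in its level set of $L|_{\Sigma_j}$. By real-analyticity, $w = w(E_0)$ on the real diameter of the disc. By symmetry, the normal derivative of $w$ vanishes there as well. Hence $w$ equals the non-zero constant $w(E_0)$ on the whole disc. This contradicts Theorem~\ref{t.uc}.

\smallskip

(b) On $\Sigma_d$ all turning points vanish, so $L = \log|V_d|$ by \eqref{e.turn}. If $|V_d| \neq 1$, the critical energies therefore lie in the zero sets of $L$ on $\Sigma_1, \ldots, \Sigma_{d-1}$. These are countable by (a).

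\smallskip

(c) By (F2) and (F4), all energies in $\Sigma_0$ are subcritical, so $\Sigma_0 = \emptyset$. By (a), the relatively open set $\Sigma \setminus \Sigma_d$ is countable. As $\Sigma$ is perfect, we conclude that $\Sigma = \Sigma_d$. In particular, $L = \log|V_d|$ on $\Sigma$ and $|V_d| \geq 1$. It remains to show that $V_k = 0$ for $0 < k < d$.

The function
$$
t(E) = \frac{L(E) - \log|V_d|}{d} = \frac1{2d} \sum_i |s_i(E)|
$$
is continuous on $\C$, harmonic off $\Sigma$, and zero on $\Sigma$. Off $\Sigma$ we can locally write $t = \Re \xi$ with $\xi$ holomorphic. Then $L(E, \pm t(E))$ is the Lyapunov exponent of $\zeta \mapsto A^E(e^{\pm \xi(E)} \zeta)$ on the unit circle, so it is subharmonic in $E$. The functions $L(E, \pm t(E)) - L(E)$ are therefore subharmonic off $\Sigma$, continuous on $\C$, and zero on $\Sigma$. They are bounded above, because $L(E) = \log|E| + o(1)$ and $e^{dt(E)} = O(|E|)$ at infinity. By the maximum principle they are non-positive.

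In view of \eqref{e.pos} and convexity, $L(E,\cdot)$ is then constant on $[-t(E), t(E)]$. So each $|s_i(E)|$ is at least $t(E)$, which is also their mean. They all equal $t(E)$, and we have shown that
\begin{equation}\label{e.slopes}
\text{for every $E \in \C$, the slopes of $L(E,\cdot)$ belong to $\{-d, 0, d\}$.}
\end{equation}

Suppose that $V_k \neq 0$ for some $0 < k < d$, and take $k$ maximal. Let $E = V_d y^d$, where $y \to \infty$ along a ray on which $V_k y^{k-d}/V_d > 0$. The equation $V(z) = E$ has $d$ roots tending to $0$ and $d$ large roots,
$$
e^{2\pi i l/d} \, y \Big( 1 - \frac{V_k y^{k-d}}{d V_d} \, e^{2\pi i lk/d} + o(|y|^{k-d}) \Big), \quad 0 \leq l < d.
$$
The numbers $\cos(2\pi lk/d)$ are not all equal. Hence there is a circle $|z| = e^s$ that has large roots on both sides and lies at distance at least $c|y|^{k-d+1}$ from each of them, with $c > 0$ independent of $y$. Factoring $z^d(V(z) - E)$, we get on this circle
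$$
|V(z) - E| \geq c' |y|^{d-1} |y|^{k-d+1} = c'|y|^k > 3.
$$
The winding number of $E - V$ is the number of large roots inside the circle, which is strictly between $0$ and $d$. By Lemma~\ref{l.large}, this contradicts \eqref{e.slopes}.
\end{proof}

We now need two further known results, valid for every analytic $f$.

\begin{itemize}
\item[(F5)] For every irrational $\alpha$, the set of subcritical energies is relatively open in $\Sigma$ \cite{A15}. For almost every $x$, the spectral measures of $H_x$ are absolutely continuous on this set \cite{A10, A23}.

\item[(F6)] For almost every $(\alpha,x)$, the spectrum of $H_x$ is pure point on $\{E : L(E) > 0\}$. This is due to Bourgain and Goldstein \cite{BG00}; see also \cite{A15} for this formulation.
\end{itemize}

Let $\nu$ be the density of states measure, that is, the $x$-average of the spectral measures of $H_x$ and $\delta_0$. It has no atoms and its support is $\Sigma$.

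\begin{proof}[Proof of Theorem~\ref{t.rigid}]
Assume (i). If there were subcritical energies, then by (F5) they would form a set of positive $\nu$-measure on which $\nu$ is absolutely continuous. This is impossible. Supercritical energies are excluded by Proposition~\ref{p.positive}. Thus (ii) holds. The implication (ii) $\Rightarrow$ (iii) is Theorem~\ref{t.level}(c) with constant $0$. Under (iii), $H_x - c$ is a critical almost Mathieu operator with the irrational frequency $d\alpha$, and (i) holds by \cite{AK06, L94}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.nosc}]
For each irrational $\alpha$, the set of critical energies is countable by Theorem~\ref{t.level}(b). Hence it supports no singular continuous measure. The rest of the spectrum is covered by (F5) and (F6).
\end{proof}

\section{Analytic Sampling Functions With Prescribed Lyapunov Exponent}\label{s.flex}

In this section we prove Theorem~\ref{t.flex}, so $\alpha$ is Diophantine. We work near a large circle $|z| = 1/\varepsilon$, in the variables $\zeta = \varepsilon z$ and $\xi = \varepsilon E$. There the operator can be diagonalized, and we take its diagonal form as the unknown.

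Let $\cA$ be the Banach algebra of Laurent series $g = \sum_n g_n \zeta^n$ with
$$
\|g\| = \sum_n (1 + |n|) 2^{|n|} |g_n| < \infty,
$$
and let $\Pi$ be the projection onto the terms with $n \geq 0$. For $\sigma \geq 0$, let $\cB_\sigma$ be the Banach algebra of series $X = \sum_{k \in \Z} X_k S^k$ with $X_k \in \cA$, product rule $S g(\zeta) = g(\omega \zeta) S$, and norm $\|X\|_\sigma = \sum_k e^{\sigma|k|} \|X_k\|$. Let $\Tr X$ be the constant Laurent coefficient of $X_0$. This is a bounded trace on $\cB_0$. In particular, $\Tr \log (XY) = \Tr \log X + \Tr \log Y$ for $X,Y$ near $1$.

For $g \in \cA$ near $\zeta$ and small $\varepsilon$, Lemma~\ref{l.diag} provides $W = g + O(\varepsilon)$ in $\cA$ and $U = 1 + O(\varepsilon)$ in $\cB_0$, both holomorphic in $(g,\varepsilon)$, such that
\begin{equation}\label{e.diag}
W + \varepsilon(S + S^{-1}) = U g U^{-1}.
\end{equation}
We write $g = \zeta e^{\gamma}$ with $\gamma \in \cA$ small, and define the holomorphic functions
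\begin{align*}
F(\xi) &= \Av_{|\zeta| = 2} \log \frac{g(\zeta) - \xi}{\zeta}, \quad |\xi| < \tfrac32, \\
G(\xi) &= \Av_{|\zeta| = 1/2} \log \Big( 1 - \frac{g(\zeta)}{\xi} \Big), \quad |\xi| > \tfrac23.
\end{align*}

\begin{lemma}\label{l.F}
Let $\gamma$ and $\varepsilon > 0$ be small, and set $V(z) = \varepsilon^{-1} W(\varepsilon z)$.

{\rm (a)} For $|\xi| \leq 5\varepsilon$, we have $F(\xi) = \Tr \log \big[ \zeta^{-1} (W + \varepsilon(S + S^{-1}) - \xi) \big]$. In particular, $W$ and $\varepsilon$ determine $F$, and $F \equiv \log W_1$ if $W_n = 0$ for all $n \geq 2$.

{\rm (b)} For $|E| \leq 5$ and $\frac12 < \varepsilon e^s < 2$, we have $L(E,s) = s + \Re F(\varepsilon E)$.

{\rm (c)} On the unit circle, $F \circ g = \gamma + G \circ g$.
\end{lemma}

\begin{proof}
(a) Denote the element in brackets by $1 + X$. By \eqref{e.diag},
$$
1 + X = (\zeta^{-1} U \zeta) \cdot \zeta^{-1}(g - \xi) \cdot U^{-1}.
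$$
All three factors are near $1$, and the contributions of the outer two to $\Tr \log$ cancel. This proves the formula. If $W_n = 0$ for $n \geq 2$, then $X - (W_1 - 1)$ contains only negative powers of $\zeta$, so $\Tr X^m = (W_1 - 1)^m$ for all $m$.

\smallskip

(b) Fix $\zeta = \varepsilon z$ and $\xi = \varepsilon E$. Represent $\cB_0$ on $\ell^2(\Z)$ by letting $u \in \cA$ act as multiplication by $u(\omega^n \zeta)$ and $S$ as the left shift. Then $X$ is tridiagonal and has small norm. If $X^{(N)}$ denotes its restriction to $[0,N-1]$, then $|D_N(z,E)| = |z|^N |\det(1 + X^{(N)})|$. By unique ergodicity, $\frac1N \tr (X^{(N)})^m \to \Tr X^m$ for each $m$, uniformly on the circle. Summing the logarithmic series, we obtain $\frac1N \log|D_N| \to s + \Re F(\xi)$ uniformly. Up to sign, each entry of $A^E_N$ is a value of $D_N$, $D_{N-1}$, or $D_{N-2}$ on the same circle, and (b) follows.

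\smallskip

(c) Fix $|\zeta_0| = 1$ and put $\xi = g(\zeta_0)$. The function
$$
\frac{g(\zeta) - \xi}{\zeta - \zeta_0} = \frac{(g(\zeta) - \xi)/\zeta}{1 - \zeta_0/\zeta} = e^{\gamma(\zeta_0)} \, \frac{1 - g(\zeta)/\xi}{1 - \zeta/\zeta_0}
$$
is holomorphic and uniformly close to $1$ on $\frac12 < |\zeta| < 2$. So its logarithm has the same mean on the two boundary circles. The middle expression shows that the outer mean is $F(\xi)$. The last one shows that the inner mean is $\gamma(\zeta_0) + G(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.flex}]
Given a small $\eta \in H^\infty(\{|\xi| < 3\})$, we look for $\gamma$ such that $F = \eta$ and $V$ is real on the unit circle.

\smallskip

\textit{Step 1: The equations.} Let $\mu_m = \Av_{|\zeta| = 1/2} g^m$, so that $|\mu_m| \leq (2/3)^m$. The part of $G \circ g$ with non-negative frequencies on the unit circle is
$$
\Phi(\gamma) = -\sum_{m \geq 1} \frac{\mu_m}{m} \, \Pi(\zeta^{-m} e^{-m\gamma}).
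$$
Since $\|\Pi(\zeta^{-m} u)\| \leq \|u\|$, the series converges in $\cA$ and is holomorphic in $\gamma$ near $0$. Both factors in each term vanish at $\gamma = 0$, so $\Phi(\gamma) = O(\|\gamma\|^2)$. The bound $\|g^m\| \leq (1+m) 2^m e^{m\|\gamma\|}$ shows that $\eta \circ g \in \cA$ depends holomorphically on $(\gamma,\eta)$. For real $\varepsilon$, consider the equations
\begin{align}
\Pi\gamma + \Phi(\gamma) - \Pi(\eta \circ g) &= 0, \label{e.I} \\
(1 - \Pi) \Big[ \zeta^{-1} \Big( W - \sum_{n \geq 1} \varepsilon^{2n} \overline{W_n} \zeta^{-n} \Big) \Big] &= 0. \label{e.II}
\end{align}
Their left-hand sides lie in complementary subspaces of $\cA$. The sum of the two is a smooth function of $(\gamma,\eta,\varepsilon)$ in the sense of real Banach spaces, and it vanishes at the origin. Its derivative in $\gamma$ at the origin is the identity, because $\zeta^{-1} W = e^\gamma$ when $\varepsilon = 0$. The implicit function theorem gives a unique small solution $\gamma$, which is smooth in $(\eta,\varepsilon)$ near $0$. Fix a small $\varepsilon > 0$, put $R = 3/\varepsilon$, and relate $h$ to $\eta$ by $h(E) = \eta(\varepsilon E)$.

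\smallskip

\textit{Step 2: The sampling function.} We have $V_n = \varepsilon^{n-1} W_n$. So \eqref{e.II} says that $V_0 = 0$ and $V_{-n} = \overline{V_n}$. Hence the Laurent series of $V$ converges for $\varepsilon/2 \leq |z| \leq 2/\varepsilon$, and $f_h(x) = V(e^{2\pi i x})$ is real-analytic and continuous in $h$. As $W$ is near $\zeta$, the function $f_h$ is near $2\cos 2\pi x$. In particular, $|f_h| \leq 3$ and $\Sigma \subseteq [-5,5]$.

By \eqref{e.I} and Lemma~\ref{l.F}(c), the Fourier coefficients $k_n$ of $(F - \eta) \circ g$ on the unit circle vanish for $n \geq 0$. The image of the unit circle under $g$ is a positively oriented Jordan curve. If $\Omega$ is its interior, Stokes' theorem gives
$$
\int_\Omega |F' - \eta'|^2 = \pi \sum_{n < 0} n |k_n|^2.
$$
The left-hand side is non-negative, so all $k_n$ vanish and $F = \eta$. By Lemma~\ref{l.F}(a), the map $h \mapsto f_h$ is injective.

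To identify $f_0$, use the inverse function theorem to find $g = \zeta + O(\varepsilon)$ with $W = \zeta + \varepsilon^2 \zeta^{-1}$. Then \eqref{e.II} holds. Also $F = 0$ by Lemma~\ref{l.F}(a), so \eqref{e.I} holds with $\eta = 0$ by Lemma~\ref{l.F}(c). Uniqueness gives $f_0(x) = 2\cos 2\pi x$.

\smallskip

\textit{Step 3: Spectral properties.} Let $E \in \Sigma$ and $s_0 = \log(1/\varepsilon)$. By Lemma~\ref{l.F}(b), $L(E,s) = s + \Re h(E)$ for $s$ near $s_0$. Since $L(E,\cdot)$ is even and convex with integer slopes,
$$
L(E,s) = \max\{ L(E), s + \Re h(E) \} \quad \text{for } 0 \leq s \leq s_0.
$$
If $\kappa(E) = 1$, then $\Re h(E) = L(E) \geq 0$. If $\kappa(E) = 0$, then $\Re h(E) < L(E)$, and $L(E) = 0$ by (F2) and (F4). This proves (a).

If $h$ is imaginary on the real axis, all energies in $\Sigma$ are critical by (a). By \cite{AFK11}, for Lebesgue almost every $E$ with $L(E) = 0$, the cocycle is analytically conjugate to a cocycle of rotations. The latter is homotopic to a constant, so $L(E,s) = 0$ for small $|s|$ and $E$ is not critical. Therefore $\Leb(\Sigma) = 0$, and the perfect set $\Sigma$ is a Cantor set.

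Finally, suppose that such an $f_h$ is a trigonometric polynomial. Since $V_1 \neq 0$, Theorem~\ref{t.level}(c) shows that it has degree one. Then $h$ is constant by Lemma~\ref{l.F}(a).
\end{proof}

\begin{appendix}

\section{The Measure of the Supercritical Spectrum}\label{a.positive}

In this section we prove an auxiliary statement used for Theorem~\ref{t.rigid}. Under a Diophantine condition it is known from work of Bourgain \cite{B02} and of Damanik, Goldstein, Schlag, and Voda \cite{DGSV18}. We need it for all irrational frequencies.

\begin{prop}\label{p.positive}
Let $\alpha$ be irrational and let $f$ be a trigonometric polynomial of degree $d \geq 1$. If $L(E_0) > 0$ for some $E_0 \in \Sigma$, then $\Leb(\Sigma) > 0$.
\end{prop}

We argue by contradiction and assume $\Leb(\Sigma) = 0$. Choose a short compact interval $I \ni E_0$ on which $L > 0$ and whose endpoints are not in $\Sigma$. Put $K = \Sigma \cap I$, so that $\nu(K) > 0$, and let $K^\delta$ be the closed $\delta$-neighborhood of $K$. We write $A_N(x)$ for $A^E_N(e^{2\pi i x})$. All estimates below are uniform in $E \in I$.

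\begin{lemma}\label{l.count}
There are $c, C > 0$ such that the following holds for $q = q_n$ and $n$ large. For every $E \in K$, there are $x \in \T$ and $\psi \neq 0$ supported in $[-q,q]$ with
\begin{equation}\label{e.quasi}
\|(H_x - E)\psi\| \leq e^{-cq} \|\psi\|.
\end{equation}
Moreover, $K^{e^{-cq}}$ has at most $q^C$ connected components.
\end{lemma}

\begin{proof}
Let $m = \lfloor q/(40d) \rfloor$, and consider the set of $x$ where the Hilbert-Schmidt norm of $A_{2m}(x)$ is less than $e^{3L(E)m/2}$. The square of this norm is a trigonometric polynomial of degree $4dm$, so the set consists of at most $q/10$ arcs. Its measure is $o(1)$, by (F3) and the inequality $\int \log\|A_{2m}\| \geq 2mL(E)$. Hence it cannot contain $q$ consecutive points of an orbit.

Take $v_j = (\psi(j), \psi(j-1))$ from (F4). By Lemma~\ref{l.bounded} with $k = l = m$, there are $j_- \in [-q,-1]$ and $j_+ \in [1,q]$ with $\|v_{j_\pm}\| \leq e^{-L(E)m/3}$. The restriction of $\psi$ to $[j_-, j_+ - 1]$ satisfies \eqref{e.quasi}.

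Let $K'$ be the set of all $E \in I$ for which such $x$ and $\psi$ exist. Then $K \subseteq K' \subseteq K^{e^{-cq}}$, so each component of $K^{e^{-cq}}$ contains a component of $K'$. The existence of $\psi$ means that the restriction of $(H_x - E)^2 - e^{-2cq}$ to $[-q,q]$ is not positive definite. By Sylvester's criterion, this says that one of $2q+1$ polynomials of degree $O(q)$ in $(E, \cos 2\pi x, \sin 2\pi x)$ is non-positive. The number of components of a set defined in this way is polynomially bounded in $q$ \cite{M64}, and $K'$ is a projection of such a set.
\end{proof}

Given $p/q = p_n/q_n$, the operator with frequency $p/q$ and phase $x$ has $q$ spectral bands. Their endpoints are Lipschitz in $x$ with constant $\|f'\|_\infty$. Let $J_j$ be the interval swept out by the $j$-th band as $x$ varies.

\begin{lemma}\label{l.liouville}
For every $b > 0$ there is $c_1 > 0$ such that the following holds if $n$ is large and $q_{n+1} \geq e^{bq_n}$. If $E \in I \cap J_j$ is at distance at least $e^{-c_1 q_n}$ from the endpoints of $J_j$, then $\dist(E,\Sigma) \leq \exp(-q_{n+1}^{1/3})$.
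\end{lemma}

\begin{proof}
Put $\vartheta = q\alpha - p$, so that $|\vartheta| \leq e^{-bq}$. Put $\Lambda = e^{qL(E)}$ and $\tau = \frac1{10} \min\{b, \min_I L\}$. Let $B(x)$ be the $q$-step transfer matrix for the frequency $p/q$. By (F3) and a telescoping sum,
\begin{equation}\label{e.telescope}
\|B(x)\| \leq \Lambda e^{o(q)}, \qquad \|A_q(y) - B(x)\| \leq \Lambda e^{o(q)} (|y - x| + |\vartheta|).
\end{equation}
The Lyapunov exponent at frequency $p/q$ is at most $\frac1q \log(1 + \max|\tr B|)$, so $\max |\tr B| \geq \Lambda e^{-o(q)}$ by (F1). Now $\tr B$ is a trigonometric polynomial of degree $d$ in the variable $qx$. By the Remez inequality, each interval of length $e^{-\tau q/(4d)}$ contains a point where $|\tr B| \geq \Lambda e^{-\tau q} > 2$. With $c_1 = \tau/(5d)$, we can therefore find two such points $x_-$ and $x_+$ with the $j$-th band below $E$ at $x_-$ and above $E$ at $x_+$. If $k_\pm$ is the number of bands above $E$ at $x_\pm$, then $k_- \neq k_+$.

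The expanding eigenvalue $\mu_\pm$ of $B(x_\pm)$ obeys $|\mu_\pm| \geq \frac12 \Lambda e^{-\tau q}$. By \eqref{e.telescope}, the basis of unit eigenvectors has condition number at most $e^{2\tau q}$. For $|y - x_\pm| \leq 3|\vartheta|^{1/2}$, the matrix of $A_q(y)$ in this basis is thus $\operatorname{diag}(\mu_\pm, \mu_\pm^{-1}) + o(|\mu_\pm|)$. In these coordinates, define the cones $\cU_\pm = \{|v_2| \leq |v_1|\}$ and $\cS_\pm = \{|v_1| \leq |v_2|\}$. Then $A_q(y)$ preserves $\cU_\pm$ and expands its vectors by a factor at least $e$. Since the determinant is one, $A_q(y)^{-1}$ does the same for $\cS_\pm$.

Lift the action of $\left(\begin{smallmatrix} a & -1 \\ 1 & 0 \end{smallmatrix}\right)$ on the projective line $\R/\pi\Z$ to $\R$, continuously in $a$, so that $a = 0$ acts as translation by $\pi/2$. Lift products factor by factor. By oscillation theory, the lift of $B(x_\pm)$ moves its eigendirections by $\pi k_\pm$. The estimates above persist while the phase and the frequency move from $(x_\pm, p/q)$ to $(y,\alpha)$. Hence the lift of $A_q(y)$ maps each lifted copy $\widetilde\cU_\pm$ of $\cU_\pm$ into $\widetilde\cU_\pm + \pi k_\pm$.

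Let $m = \lfloor |\vartheta|^{-1/2} \rfloor$, and choose an integer $T > 2m$ such that $x_- + T\vartheta$ is within $|\vartheta|$ of $x_+$ in $\T$. We claim that $A_{Tq}(x) v \in \cS_+$ for some $x$ between $x_-$ and $x_- + \vartheta$ and some non-zero $v \in \cU_-$. Otherwise, by connectedness, the lifts of all these matrices would map $\widetilde\cU_-$ into a single copy $\widetilde\cU_+$. The identity
$$
A_{Tq}(x_- + \vartheta) A_q(x_-) = A_q(x_- + T\vartheta) A_{Tq}(x_-),
$$
which also holds for the lifts, would then give $k_- = k_+$. This proves the claim.

The solution with initial vector $v$ grows by a factor at least $e^{m - 2\tau q}$ from the site $0$ to the site $mq$, and also from $Tq$ back to $(T-m)q$. Restricting it to $[0, Tq - 1]$ yields $\dist(E,\Sigma) \leq 2e^{2\tau q - m} \leq \exp(-q_{n+1}^{1/3})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.positive}]
Let $m_n = \Leb(K^{e^{-cq_n}})$. By assumption $m_n \to 0$. Lemma~\ref{l.count} gives, for large $n$ and all $\delta > 0$,
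\begin{equation}\label{e.nbhd}
\Leb(K^\delta) \leq m_{n+1} + 2\delta q_{n+1}^C.
\end{equation}
Let $\beta = \limsup q_n^{-1} \log q_{n+1}$. Fix $0 < b \leq c/(2C)$, with $b < \beta$ if $\beta > 0$.

If $q_{n+1} < e^{bq_n}$, then \eqref{e.nbhd} gives $m_n \leq m_{n+1} + 2e^{-cq_n/2}$. If $q_{n+1} \geq e^{bq_n}$, let $\mathcal J_n$ be the set of points of $I$ within distance $2e^{-cq_n} + \|f'\|_\infty e^{-bq_n}$ of $\bigcup_j J_j$. It is a union of at most $q_n$ intervals. It contains $K^{e^{-cq_n}}$, as one sees by replacing $\alpha$ with $p_n/q_n$ in \eqref{e.quasi}. Lemma~\ref{l.liouville} and \eqref{e.nbhd} with $\delta = \exp(-q_{n+1}^{1/3})$ give
$$
m_n \leq \Leb(\mathcal J_n) \leq m_{n+1} + e^{-c_2 q_n}
$$
for some $c_2 > 0$. Summing these estimates, we find $c_3 > 0$ such that, for large $n$, the numbers $m_n$ and $\Leb(\mathcal J_n)$ (when defined) are at most $e^{-c_3 q_n}$.

\smallskip

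\textit{Case 1: $\beta = 0$.} Then $L$, and with it the distribution function of $\nu$, is H\"older continuous near every energy where $L > 0$ \cite{HZ, YZ14}. Since $K$ is covered by $q_n^C$ intervals of length at most $e^{-c_3 q_n}$, we get $\nu(K) = 0$.

\smallskip

\textit{Case 2: $\beta > 0$.} By the Thouless formula, (F1), and Dini's theorem, the functions $\int \log \max\{|E - E'|, \delta\} \, d\nu(E')$ converge to $L(E)$ uniformly on $I$ as $\delta \to 0$. Taking $\delta = \ell^{1/2}$ shows that subintervals of $I$ of length at most $\ell$ have $\nu$-measure $o(1/|\log \ell|)$, uniformly as $\ell \to 0$. The set $\mathcal J_n$ is defined for infinitely many $n$, so $\nu(K) \leq q_n \cdot o(1/q_n)$ along a subsequence. Again $\nu(K) = 0$.

\smallskip

Both cases contradict $\nu(K) > 0$.
\end{proof}

\section{A Diagonalization Lemma}\label{a.diag}

The following statement is a version of the inverse spectral theorems of Craig \cite{C83} and P\"oschel \cite{P83}. We repeat their Newton scheme because we need holomorphic dependence on the data. The algebras are those of Section~\ref{s.flex}.

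\begin{lemma}\label{l.diag}
Let $\alpha$ be Diophantine. On a neighborhood of $(\zeta,0)$ in $\cA \times \C$, there are holomorphic maps $(g,\varepsilon) \mapsto W \in \cA$ and $(g,\varepsilon) \mapsto U \in \cB_0$ that satisfy \eqref{e.diag} and $\|W - g\| + \|U - 1\|_0 \leq C|\varepsilon|$.
\end{lemma}

\begin{proof}
Write $\|u\|_* = \sum_n 2^{|n|} |u_n|$, so that $\|u\| = \|u\|_* + \|\zeta u'\|_*$. Let $\|g - \zeta\| < 1/4$ and $k \neq 0$. Since $|\omega^{kn} - 1| \leq |n| |\omega^k - 1|$, we have
$$
g(\omega^k \zeta) - g(\zeta) = (\omega^k - 1) \zeta (1 + r_k) \quad \text{with } \|r_k\|_* \leq \tfrac12.
$$
The reciprocal $\Gamma_k$ of this function obeys $\|\Gamma_k\|_* \leq 4/|\omega^k - 1|$. Differentiating, we get $\|\Gamma_k\| \leq \|\Gamma_k\|_* + 2\|g\| \|\Gamma_k\|_*^2 \leq C|k|^{2p}$. If $Q \in \cB_\sigma$ has $Q_0 = 0$, then $Y = \sum_{k \neq 0} \Gamma_k Q_k S^k$ therefore satisfies
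\begin{equation}\label{e.homological}
Yg - gY = Q, \qquad \|Y\|_{\sigma/2} \leq C\sigma^{-2p} \|Q\|_\sigma.
\end{equation}

We construct $W^{(n)} \in \cA$ and $U^{(n)}, P^{(n)} \in \cB_{2^{-n}}$ with
$$
(U^{(n)})^{-1} \big( W^{(n)} + \varepsilon(S + S^{-1}) \big) U^{(n)} = g + P^{(n)},
$$
starting from $W^{(0)} = g$, $U^{(0)} = 1$, and $P^{(0)} = \varepsilon(S + S^{-1})$. Put $\rho_n = \|P^{(n)}\|_{2^{-n}}$. As long as $\|U^{(n)} - 1\|_{2^{-n}} \leq 1/10$, the linear map $u \mapsto ((U^{(n)})^{-1} u U^{(n)})_0$ on $\cA$ is within $1/2$ of the identity. So there is a unique $u \in \cA$ for which $Q = P^{(n)} + (U^{(n)})^{-1} u U^{(n)}$ has $Q_0 = 0$, and $\|u\| \leq 2\rho_n$. With $Y$ from \eqref{e.homological}, we have $(g + Q)(1 + Y) = (1 + Y)g + QY$. We may thus take
$$
W^{(n+1)} = W^{(n)} + u, \quad U^{(n+1)} = U^{(n)}(1 + Y), \quad P^{(n+1)} = (1 + Y)^{-1} QY.
$$
Then $\|Y\|_{2^{-n-1}} \leq C^{n+1} \rho_n$ and $\rho_{n+1} \leq C^{n+1} \rho_n^2$. For small $|\varepsilon|$, induction gives $\rho_n \leq (C'|\varepsilon|)^{2^n}$ and keeps $U^{(n)} - 1$ and $W^{(n)} - g$ of size $O(\varepsilon)$. Each step is holomorphic in $(g,\varepsilon)$, and the sequences converge uniformly. Their limits have the stated properties.
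\end{proof}

\end{appendix}

\end{document}
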